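# AMENABILITY AND THE COMPLETE BOUNDEDNESS OF MULTIPLIERS

Claude

*Autonomous unpublished manuscript*

## § 0. Introduction.

Fix a discrete group $G$, with left regular representation $\lambda$ and reduced $C^*$-algebra $C^*_\lambda(G)$. A function $\varphi:G\to\mathbb C$ defines a linear map $M_\varphi:\lambda(x)\mapsto\varphi(x)\lambda(x)$. We call $\varphi$ a *bounded multiplier*, respectively a *c.b. multiplier*, when $M_\varphi$ extends to a bounded, respectively completely bounded, map on $C^*_\lambda(G)$. The two spaces of multipliers are denoted by $MA(G)$ and $M_{cb}A(G)$, and their norms by $\|\varphi\|_M$ and $\|\varphi\|_{cb}$ (see [DCH]).

We prove that these spaces coincide only when $G$ is amenable.

**Theorem 0.1.** *For a discrete group $G$, the following are equivalent.*

*(i) $G$ is amenable.*

*(ii) Every bounded multiplier of $C^*_\lambda(G)$ is completely bounded.*

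*(iii) For some constant $C$, every finitely supported $\varphi$ satisfies $\|\varphi\|_{cb}\le C\|\varphi\|_M$.*

*(iv) Whenever a function $\varphi$ satisfies, for some $C$ and all finitely supported $a:G\to\mathbb C$,*
$$\Big\|\sum\varphi(x)a(x)\lambda(x)\Big\|\le C\Big(\sum|a(x)|^2\Big)^{1/2},\tag{0.1}$$
*it also satisfies, for some $C'$ and all finitely supported $a:G\to B(\ell_2)$,*
$$\Big\|\sum\varphi(x)\lambda(x)\otimes a(x)\Big\|\le C'\max\Big\{\Big\|\sum a(x)^*a(x)\Big\|^{1/2},\Big\|\sum a(x)a(x)^*\Big\|^{1/2}\Big\}.\tag{0.2}$$

Pisier [P] showed that (0.2) characterizes the functions all of whose sign changes are c.b. multipliers, and that it suffices to test almost all sign changes. Our examples are of this random kind.

**Theorem 0.2.** *On every non-amenable discrete group there is a function $\varphi\ge0$ satisfying (0.1) with $C=1$ and having the following properties.*

*(a) $\|\varepsilon\varphi\|_M\le1$ for every function $\varepsilon$ with $|\varepsilon|\le1$.*

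*(b) For almost every $\varepsilon\in\{-1,1\}^G$, the multiplier $\varepsilon\varphi$ is not completely bounded.*

Both theorems are proved in section 2.

**Remark.** Let $B(G)$ be the space of coefficients of unitary representations. Then
$$B(G)\subset M_{cb}A(G)\subset MA(G),$$
with equalities if $G$ is amenable. Nebbia [N] proved that $B(G)=MA(G)$ forces amenability, and Losert [L] extended this to locally compact groups. Bożejko [B2] proved that equality in the first inclusion already forces amenability. The recent solution [O] of Dixmier's problem also concerns the first inclusion, since coefficients of uniformly bounded representations are c.b. multipliers. It is not used here.

Theorem 0.1 deals with the second inclusion. This was known to be strict for non-abelian free groups ([B1], see also [HSS]), hence for groups containing them. To our knowledge the general case was open. Discreteness cannot be dropped, since Losert has shown that $M_{cb}A(G)=MA(G)$ for $G=SL_2(\mathbb R)$ (see [BF]).

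The examples in [B1] rest on lacunary subsets of free groups. Such sets are not available in general. Indeed, there are non-amenable groups on which every function satisfying (0.2) belongs to a fixed $\ell_p$ with $p<\infty$ [GGMT]. These groups contain no infinite $L$-set in the sense of [P].

Our proof compares two norms on non-negative functions, $U$ and $T$, which govern (0.1) and (0.2) respectively. We first test them on the convolution powers of a random walk. If the ratio $T/U$ does not tend to infinity along these powers, a limit procedure gives a compact operator that is an eigenvector of the walk acting by conjugation. An equality case in the Cauchy–Schwarz inequality shows that this operator commutes with all its conjugates. From its joint eigenspaces we obtain an amenable subgroup $K$. The cosets of $K$ then behave like free generators, and the sets $g_iKg_j^{-1}$ can replace the words of length two in a free group.

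In section 3 we deduce a version for positive maps. For free groups it is due to de Cannière and Haagerup [DCH].

**Corollary 0.3.** *Let $n\ge1$. A discrete group $G$ is amenable if and only if every $n$-positive multiplier of $C^*_\lambda(G)$ is completely positive.*

## § 1. Preliminary background.

For $\psi:G\to[0,\infty)$ we put
$$U(\psi)=\sup_{\|\xi\|_2=\|\eta\|_2=1}\ \sum_x\psi(x)\,|\langle\lambda(x)\xi,\eta\rangle|^2,$$
$$T(\psi)=\sup_{E,F}\ \frac1{\max(|E|,|F|)}\sum_{s\in E,\,t\in F}\psi(st^{-1}),$$
where $E,F$ run over the non-empty finite subsets of $G$. Both quantities are monotone, homogeneous and countably subadditive in $\psi$, and both dominate $\sup\psi$.

We shall use the following result, [P, Theorem 0.1], which builds on work of Varopoulos [V].

**Theorem 1.1.** *For $\varphi:G\to\mathbb C$, the following are equivalent.*

*(i) $\varepsilon\varphi$ is a c.b. multiplier for every bounded function $\varepsilon$.*

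*(ii) $\varepsilon\varphi$ is a c.b. multiplier for almost every choice of signs $\varepsilon$.*

*(iii) $T(|\varphi|^2)<\infty$.*

*(iv) $\varphi$ satisfies (0.2).*

The role of $U$ is elementary.

**Lemma 1.2.** *The best constant in (0.1) is $U(|\varphi|^2)^{1/2}$, and $\|\varphi\|_M\le U(|\varphi|^2)^{1/2}$.*

**Proof.** For the first assertion, take the supremum of $|\sum\varphi(x)a(x)\langle\lambda(x)\xi,\eta\rangle|$ over $\|a\|_2\le1$, and then over unit vectors $\xi,\eta$. The second follows from the first, since $\|a\|_2\le\|\sum a(x)\lambda(x)\|$. ∎

In particular, if $\psi$ is defined on a subgroup and extended by zero, then $U(\psi)$ is unchanged. Clearly $T(\psi)$ does not decrease.

Since $|\langle\lambda(x)\xi,\eta\rangle|\le\langle\lambda(x)|\xi|,|\eta|\rangle$, non-negative vectors suffice to compute $U$. *From now on, until the proof of Theorem 0.2, $G$ is countable and Hilbert spaces are real.* An operator is called *positive* if it is positive semi-definite. It is called *order preserving* if it maps non-negative functions to non-negative functions.

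We write $S_2$ for the Hilbert–Schmidt class, with norm $\|\cdot\|_2$, and $P_\xi$ for the operator $\eta\mapsto\langle\eta,\xi\rangle\xi$. For summable $\psi\ge0$ and $A\in B(\ell_2(G))$, let
$$\Phi_\psi(A)=\sum_x\psi(x)\lambda(x)A\lambda(x)^{-1}.$$
Then, with the scalar product of $S_2$,
$$\langle\Phi_\psi(P_\xi),P_\eta\rangle=\sum_x\psi(x)\langle\lambda(x)\xi,\eta\rangle^2.\tag{1.1}$$
So $U$ tests $\Phi_\psi$ on projections of rank one. The next lemma shows that $T$ controls projections of every rank.

**Lemma 1.3.** *If $P$ is an orthogonal projection of rank $N$ on $\ell_2(G)$, then $\langle\Phi_\psi(P),P\rangle\le2N\,T(\psi)$.*

**Proof.** Let $d(y)=\langle P\delta_y,\delta_y\rangle$, so that $\sum d(y)=N$. Given $x\in G$, let $A=\{y:d(y)\le d(xy)\}$. Writing $\lambda(x)=\lambda(x)1_A+1_{xA^c}\lambda(x)$, we get
$$\|P\lambda(x)P\|_2^2\le2\|1_AP\|_2^2+2\|P1_{xA^c}\|_2^2=2\sum_y\min(d(y),d(xy)).$$
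Put $E_r=\{d>r\}$, which is finite for $r>0$. Multiplying by $\psi(x)$ and summing gives
$$\langle\Phi_\psi(P),P\rangle\le2\int_0^\infty\sum_{s,t\in E_r}\psi(st^{-1})\,dr\le2T(\psi)\int_0^\infty|E_r|\,dr=2N\,T(\psi).\qquad∎$$

We call a probability measure $\mu$ on a countable group *admissible* if $\mu=\nu*\nu$ for some symmetric probability $\nu$ of full support. Then $\mu$ acts as a positive contraction in every orthogonal representation.

Fix an admissible $\mu$ on $G$. Denote its convolution powers by $\mu^n$, and let $\rho=\|\lambda(\mu)\|$. We recall two standard facts. By Fell's absorption principle, $0\le\Phi_\mu\le\rho$ as an operator on $S_2$. Also $\mu^n(e)^{1/n}\to\rho$, because the canonical trace is faithful.

A family $(\alpha_k)$ of non-negative numbers is *in weak $\ell_2$* if $\sup_{r>0}r^2\,|\{k:\alpha_k>r\}|<\infty$. For $N\ge1$ define
$$f_N(t)=t\,\Big(1+\frac{\log t}N\Big)_+\quad(0<t\le1),\qquad f_N(0)=0.$$
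This function vanishes on $[0,e^{-N}]$, and $f_N(t)\to t$ uniformly on $[0,1]$.

The next lemma is the classical logarithmic cut-off argument for recurrence, applied after a ground state transform (see [W]).

**Lemma 1.4.** *Let $(p_{kl})$ be a symmetric non-negative matrix on a countable set, with row sums at most $1$. Let $(\alpha_k)$ be in weak $\ell_2$, with $0<\alpha_k\le1$ and $\sum_lp_{kl}\alpha_l=\rho\alpha_k$ for all $k$. Then*
$$\rho\sum_kf_N(\alpha_k)^2-\sum_{k,l}p_{kl}f_N(\alpha_k)f_N(\alpha_l)\longrightarrow0\qquad(N\to\infty).$$

**Proof.** The family $\beta_k=f_N(\alpha_k)/\alpha_k$ is finitely supported. By the eigenvalue equation and symmetry, the expression in the statement equals
$$\sum_{(k,l):\ \alpha_k>\alpha_l}p_{kl}\,\alpha_k\alpha_l\,(\beta_k-\beta_l)^2.$$
Only terms with $\alpha_k>e^{-N}$ contribute. We have $|\beta_k-\beta_l|\le N^{-1}\log(\alpha_k/\alpha_l)$, and $t\log^2t\le1$ on $(0,1]$. The sum is therefore at most
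$$N^{-2}\sum_{\alpha_k>e^{-N}}\alpha_k^2.$$
This is $O(1/N)$, because $(\alpha_k)$ is in weak $\ell_2$. ∎

Finally, fix a free ultrafilter $\mathcal U$ on $\mathbb N$. Let $\mathcal H$ be the ultrapower of $\ell_2(G)$ along $\mathcal U$, and let $\pi$ be the representation of $G$ on $\mathcal H$ induced by $\lambda$. Then
$$\|\pi(\mu)\|\le\rho.\tag{1.2}$$
The space $\mathcal H$ is a Banach lattice in which disjoint vectors are orthogonal. Hence it can be identified, as a Hilbert space and as a lattice, with $L_2(\Omega)$ for some measure space $\Omega$ [LT, Theorem 1.b.2]. Each $\pi(g)$ is a lattice isomorphism, so
$$\pi(g)\Big(\sum_1^r\xi_i^2\Big)^{1/2}=\Big(\sum_1^r(\pi(g)\xi_i)^2\Big)^{1/2}.\tag{1.3}$$

**Remark 1.5.** Let $K$ be a subgroup of $G$, and let $W\neq0$ be a finite-dimensional $\pi(K)$-invariant subspace of $\mathcal H$. If $(\xi_i)$ is an orthonormal basis of $W$, the function $\xi_W=(\sum\xi_i^2)^{1/2}$ does not depend on the basis. By (1.3) it is fixed by $\pi(K)$. Moreover $|\xi|\le\|\xi\|\,\xi_W$ for every $\xi\in W$.

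The existence of $W$ also forces $K$ to be amenable. Indeed, a sequence representing $\xi_W$ gives almost invariant vectors for $\lambda|_K$, which is a multiple of the regular representation of $K$.

## § 2. Main results.

Consider a function $v:G\to(0,1]$ such that
$$\sum_g\mu(g)v(gx)=\rho\,v(x)\qquad(x\in G).\tag{2.1}$$
Its *stabilizer* is the subgroup
$$K=\{k\in G:\ v(xk)=v(x)\ \text{for all }x\in G\}.$$
We call $v$ *critical* if, as a function on $G/K$, it is in weak $\ell_2$.

Theorem 0.2 will follow from the next two statements.

**Theorem 2.1.** *If $T(\mu^n)/U(\mu^n)$ does not tend to infinity, then there is a critical function whose stabilizer is amenable.*

**Theorem 2.2.** *Let $K$ be the stabilizer of a critical function, and assume that $K$ is amenable. Let $\kappa$ be an admissible probability on $K$, and let $g_1K,\dots,g_mK$ be distinct cosets. Then the functions*
$$\Psi_n=\sum_{i,j=1}^m\delta_{g_i}*\kappa^n*\delta_{g_j^{-1}}$$
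*satisfy $T(\Psi_n)\ge m$ for all $n$, and $\limsup_nU(\Psi_n)\le1$.*

Both proofs rest on one lemma. Let $\tau$ be an orthogonal representation of $G$ on a Hilbert space $V$, and let $V_0\subset V$ be an invariant linear subspace. For a linear map $A$ from $V$ or $V_0$ into $\mathcal H$, write $A^g=\pi(g)A\tau(g)^{-1}$. If $A:V\to\mathcal H$ is bounded and of finite rank, put
$$\mathcal E(A)=\rho\|A\|_2^2-\sum_g\mu(g)\langle A^g,A\rangle.$$

**Lemma 2.3.** *Let $A_N:V\to\mathcal H$ be bounded finite rank operators with $\mathcal E(A_N)\to0$. Assume that $Aw=\lim_NA_Nw$ exists for every $w\in V_0$. Then for all $g\in G$ and $w,w'\in V_0$,*
$$(Aw)\,(A^gw')=(Aw')\,(A^gw)\qquad\text{a.e. on }\Omega.\tag{2.2}$$

**Proof.** For vectors $a,b$ in a Hilbert space, put
$$\Delta(a,b)=\|a\|\,\|b\|-\langle a,b\rangle\ge0.$$
If $Q$ is an orthogonal projection, the Cauchy–Schwarz inequality in $\mathbb R^2$ gives
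$$\Delta(a,b)\ge\Delta(Qa,Qb)+\Delta(Q^\perp a,Q^\perp b)\ge\Delta(Qa,Qb).\tag{2.3}$$

Let $(w_i)$ be an orthonormal basis of the finite-dimensional space $(\ker A_N)^\perp$. Define $a_N:\Omega\to V$ by $a_N=\sum_i(A_Nw_i)\,w_i$. Then $A_Nw=\langle a_N(\cdot),w\rangle$ for all $w\in V$. The function $\theta=\|a_N(\cdot)\|$ belongs to $\mathcal H$ and has norm $\|A_N\|_2$.

Let $a_N^g$ be the function associated in the same way with $A_N^g$. Computing it in the basis $(\tau(g)w_i)$ and using (1.3), we find $\|a_N^g(\cdot)\|=\pi(g)\theta$. Therefore, by (1.2),
$$\sum_g\mu(g)\int\Delta(a_N,a_N^g)=\langle\pi(\mu)\theta,\theta\rangle-\sum_g\mu(g)\langle A_N^g,A_N\rangle\le\mathcal E(A_N).$$
Since $\mu$ has full support, $\int\Delta(a_N,a_N^g)\to0$ for each $g$.

The difference of the two sides of (2.2) is bilinear and alternating in $(w,w')$. So we may assume that $w,w'$ are orthonormal. Apply (2.3) with $Q$ the projection onto their span, and let $N\to\infty$. This gives
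$$\int\Delta\big((Aw,Aw'),(A^gw,A^gw')\big)=0.$$
Thus these two $\mathbb R^2$-valued functions are linearly dependent at almost every point, which is (2.2). ∎

**Proof of Theorem 2.1.** Write $\Phi=\Phi_\mu$ and $u_n=U(\mu^n)$. By assumption, there are a constant $C$ and integers $n_r\to\infty$ such that $T(\mu^{n_r})\le Cu_{n_r}$.

*Step 1. There is a non-zero operator $H$ on $\mathcal H$ which is positive, order preserving, compact and of norm at most $1$,  whose eigenvalues are in weak $\ell_2$, and which satisfies*
$$\sum_g\mu(g)\,\pi(g)H\pi(g)^{-1}=\rho H.\tag{2.4}$$

Since $\Phi^n$ is positive on $S_2$, (1.1) and Cauchy–Schwarz give
$$u_n=\sup_{\|\xi\|=1}\langle\Phi^nP_\xi,P_\xi\rangle.$$
Choose a unit vector $\xi_n\ge0$ with $\langle\Phi^nP_{\xi_n},P_{\xi_n}\rangle\ge u_n/2$, and set
$$H_n=u_n^{-1}\,\Phi^n(P_{\xi_n}).$$
This operator is positive and order preserving. It satisfies $\|H_n\|\le1$ and $\langle H_n\xi_n,\xi_n\rangle\ge1/2$.

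Let $0<\delta<\rho$. On $[0,\rho]$ we have $0\le(\rho-t)t^n\le\delta t^n+(\rho-\delta)^n$. So the positive operator $R_n=(\rho-\Phi)\Phi^n$ on $S_2$ satisfies
$$\langle R_nP_\eta,P_\eta\rangle\le\delta u_n+(\rho-\delta)^n$$
for every unit vector $\eta$. By Cauchy–Schwarz, the same bound holds for $|\langle R_nP_{\xi_n},P_\eta\rangle|$. As $\rho H_n-\Phi(H_n)$ is self-adjoint, this means
$$\|\rho H_n-\Phi(H_n)\|\le\delta+(\rho-\delta)^n/u_n.$$
Now $u_n\ge\mu^n(e)$ and $\mu^n(e)^{1/n}\to\rho$. Hence $\|\rho H_n-\Phi(H_n)\|\to0$.

If $n=n_r$ and $P$ is a projection of rank $N$, then Cauchy–Schwarz and Lemma 1.3 give
$${\rm tr}(H_nP)\le u_n^{-1}\,\langle\Phi^nP_{\xi_n},P_{\xi_n}\rangle^{1/2}\,\langle\Phi^nP,P\rangle^{1/2}\le(2CN)^{1/2}.$$

Let $H$ be the ultraproduct of the sequence $(H_{n_r})_r$. It is non-zero, positive, order preserving and contractive, and it satisfies (2.4). A finite orthonormal family in $\mathcal H$ can be represented by orthonormal families in $\ell_2(G)$. Thus ${\rm tr}(HP)\le(2CN)^{1/2}$ for every projection $P$ of rank $N$ on $\mathcal H$. It follows that $H$ is compact and that its $N$-th eigenvalue is at most $(2C/N)^{1/2}$.

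*Step 2. The operators $H^g=\pi(g)H\pi(g)^{-1}$ commute with one another.*

Let $(\zeta_k)$ be an orthonormal basis of the closure of the range of $H$, with $H\zeta_k=\alpha_k\zeta_k$ and $\alpha_k>0$. The matrix
$$p_{kl}=\sum_g\mu(g)\langle\pi(g)\zeta_l,\zeta_k\rangle^2$$
is symmetric and has row sums at most $1$. By (2.4), $\sum_lp_{kl}\alpha_l=\rho\alpha_k$.

Take $V=V_0=\mathcal H$, $\tau=\pi$ and $A_N=f_N(H)$. Then $A_N$ has finite rank and $A_N\to H$. Moreover $\mathcal E(A_N)$ is exactly the expression in Lemma 1.4, so it tends to $0$. Lemma 2.3 yields
$$(H\xi')\,(H^g\xi)=(H\xi)\,(H^g\xi')\qquad(\xi,\xi'\in\mathcal H).\tag{2.5}$$

All the terms in (2.4) are order preserving, so
$$|H^g\xi|\le\rho\,\mu(g)^{-1}H|\xi|\qquad(\xi\in\mathcal H).\tag{2.6}$$
Put $\xi'=\sum_k2^{-k}|\zeta_k|$, and let $\Omega_0$ be the support of $H\xi'$. We have $H\xi'\ge2^{-k}\alpha_k|\zeta_k|$ for all $k$. Hence every function in the range of $H$ vanishes outside $\Omega_0$. By (2.6), so does every function in the range of $H^g$.

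Define $c_g=(H^g\xi')/(H\xi')$ on $\Omega_0$, and $c_g=0$ elsewhere. This function is bounded, by (2.6). We regard it as a multiplication operator. Then (2.5) says that $H^g=c_gH$. Taking adjoints, we get $c_gH=Hc_g$. Consequently
$$H^gH^{g'}=c_gc_{g'}H^2=H^{g'}H^g.$$

*Step 3. Construction of the critical function.*

The self-adjoint commuting operators $H^g$ preserve the eigenspace of $H$ for the eigenvalue $\|H\|$, which is finite-dimensional. So they have a common eigenvector in that space. In other words, there is a function $v:G\to[0,1]$ with $v(e)>0$ such that
$$W_v=\{\xi\in\mathcal H:\ H\pi(x)\xi=v(x)\pi(x)\xi\ \text{for all }x\in G\}$$
is non-zero. This space is finite-dimensional.

Apply (2.4) to $\pi(x)\xi$ with $0\neq\xi\in W_v$. Since $\mu$ is symmetric, we obtain (2.1). Since $\mu$ has full support, it follows that $v>0$ everywhere.

Let $K$ be the stabilizer of $v$, and write $v_y(x)=v(xy)$. Then $\pi(y)W_v=W_{v_y}$. In particular $W_v$ is $\pi(K)$-invariant, so $K$ is amenable by Remark 1.5.

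Distinct cosets $yK$ give distinct functions $v_y$, hence orthogonal joint eigenspaces $W_{v_y}$. On $W_{v_y}$ the operator $H$ is the scalar $v(y)$. Thus $(v(y))_{y\in G/K}$ is a subfamily of the eigenvalues of $H$, counted with multiplicity. It is therefore in weak $\ell_2$. ∎

For Theorem 2.2 we need to know how the stabilizer acts on $\mathcal H$.

**Lemma 2.4.** *Let $K$ be the stabilizer of a critical function $v$. Let $\mathcal A$ be the closure of the union of all finite-dimensional $\pi(K)$-invariant subspaces of $\mathcal H$. Then the subspaces $\pi(y)\mathcal A$, for $y\in G/K$, are mutually orthogonal.*

**Proof.** The sum of two finite-dimensional invariant subspaces is again one. So it is enough to prove that $W\perp\pi(y)W$ for each such subspace $W\ne0$ and each $y\notin K$. Let $\xi=\xi_W$ be the $K$-fixed vector of Remark 1.5. By that remark, it suffices to show that the pointwise product $\xi\cdot\pi(y)\xi$ is zero.

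Let $\tau$ be the natural representation on $V=\ell_2(G/K)$, and let $V_0$ be the space of finitely supported functions. Define
$$A_N\delta_{xK}=f_N(v(x))\,\pi(x)\xi,\qquad A\delta_{xK}=v(x)\,\pi(x)\xi.$$
These formulas depend only on the coset $xK$. Each $A_N$ has finite rank, and $A_N\to A$ pointwise on $V_0$. Moreover
$$A_N^g\delta_{xK}=f_N(v(g^{-1}x))\,\pi(x)\xi.$$
Hence $\mathcal E(A_N)$ is $\|\xi\|^2$ times the expression in Lemma 1.4, taken for the family $v$ and the transition matrix of the $\mu$-random walk on $G/K$. So $\mathcal E(A_N)\to0$.

Lemma 2.3, with $w=\delta_K$ and $w'=\delta_{yK}$, now gives
$$\big(v(e)v(g^{-1}y)-v(y)v(g^{-1})\big)\ \xi\cdot\pi(y)\xi=0\qquad(g\in G).$$
Suppose that $\xi\cdot\pi(y)\xi\neq0$. Then $v(xy)=c\,v(x)$ for all $x$, where $c=v(y)/v(e)>0$. So $v(y^l)=c^lv(e)$ for all $l\in\mathbb Z$. As $v$ is bounded, $c=1$. This means that $y\in K$, a contradiction. ∎

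**Proof of Theorem 2.2.** For a finite set $F\subset K$, let $E=\bigcup_ig_iF$. Then $|E|=m|F|$, and
$$\sum_{s,t\in E}\Psi_n(st^{-1})\ge m^2\sum_{a,b\in F}\kappa^n(ab^{-1})=m^2\sum_{k\in K}\kappa^n(k)\,|kF\cap F|.$$
Letting $F$ run through a Følner sequence of $K$, we get $T(\Psi_n)\ge m$.

For the upper bound, put
$$b_n(\zeta)=\langle\Phi_\kappa^nP_\zeta,P_\zeta\rangle^{1/2}\qquad(\zeta\in\ell_2(G)).$$
Since $\Phi_\kappa$ is a positive contraction on $S_2$, this quantity is non-increasing in $n$. By (1.1) and Cauchy–Schwarz,
$$\sum_x\Psi_n(x)\langle\lambda(x)\xi,\eta\rangle^2=\sum_{i,j}\big\langle\Phi_\kappa^nP_{\lambda(g_j)^{-1}\xi},P_{\lambda(g_i)^{-1}\eta}\big\rangle\le\sum_{i,j}b_n(\lambda(g_j)^{-1}\xi)\,b_n(\lambda(g_i)^{-1}\eta).$$
Therefore
$$U(\Psi_n)^{1/2}\le\sup_{\|\xi\|=1}\ \sum_jb_n(\lambda(g_j)^{-1}\xi).\tag{2.7}$$

Let $q$ be the orthogonal projection of $\mathcal H$ onto $\mathcal A$. We claim that if $n_r\to\infty$ and $\zeta\in\mathcal H$ is represented by $(\zeta_r)$, then
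$$\lim_{\mathcal U}b_{n_r}(\zeta_r)\le\|q\zeta\|^2.\tag{2.8}$$

Let $\widetilde\Phi$ be the positive contraction $A\mapsto\sum_k\kappa(k)\pi(k)A\pi(k)^{-1}$ on $S_2(\mathcal H)$. By monotonicity in $n$, for every fixed $l$,
$$\lim_{\mathcal U}b_{n_r}(\zeta_r)^2\le\sum_k\kappa^l(k)\langle\pi(k)\zeta,\zeta\rangle^2=\langle\widetilde\Phi^lP_\zeta,P_\zeta\rangle.$$
As $l\to\infty$, the operators $\widetilde\Phi^lP_\zeta$ converge in $S_2(\mathcal H)$ to the orthogonal projection $D$ of $P_\zeta$ onto the fixed space of $\widetilde\Phi$. Thus the left side of (2.8) is at most $\|D\|_2$.

By strict convexity of the Hilbert norm, $D$ commutes with $\pi(K)$. It is also self-adjoint and compact. Its eigenspaces for non-zero eigenvalues therefore lie in $\mathcal A$, so $D=qDq$. Hence
$$\|D\|_2^2=\langle D\zeta,\zeta\rangle\le\|D\|_2\,\|q\zeta\|^2,$$
which proves (2.8).

Now take any $n_r\to\infty$ and any unit vectors $\xi_r$, representing a unit vector $\xi\in\mathcal H$. By (2.8) and Lemma 2.4,
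$$\lim_{\mathcal U}\sum_jb_{n_r}(\lambda(g_j)^{-1}\xi_r)\le\sum_j\|q\,\pi(g_j)^{-1}\xi\|^2\le1.$$
Together with (2.7), this gives $\limsup_nU(\Psi_n)\le1$. ∎

We now return to arbitrary discrete groups and complex scalars.

**Proof of Theorem 0.2.** A non-amenable group has a countable non-amenable subgroup. We first work in such a subgroup and show that
$$\sup\{T(\psi)/U(\psi):\ 0\neq\psi\in\ell_1,\ \psi\ge0,\ \psi\text{ symmetric}\}=\infty.\tag{2.9}$$
If $T(\mu^n)/U(\mu^n)\to\infty$, there is nothing to prove. Otherwise Theorem 2.1 gives a critical function with amenable stabilizer $K$. This subgroup has infinite index, since the group is not amenable. So Theorem 2.2 applies with $m$ arbitrarily large. The functions $\Psi_n$ are symmetric, and (2.9) follows. By the observation after Lemma 1.2, (2.9) also holds in $G$.

Choose $\psi_k\ge0$ with $U(\psi_k)\le2^{-k}$ and $T(\psi_k)\ge k$ for $k\ge1$, and put
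$$\varphi=\Big(\sum_k\psi_k\Big)^{1/2}.$$
Then $U(\varphi^2)\le1$ and $T(\varphi^2)=\infty$. Lemma 1.2 gives (0.1) with $C=1$, and also (a).

By Theorem 1.1, the event that $\varepsilon\varphi$ is c.b. does not have probability one. This event is unaffected by changing finitely many signs. By the zero-one law it has probability zero, which is (b). ∎

**Proof of Theorem 0.1.** Suppose that $G$ is amenable and that $\varphi$ is a bounded multiplier. Composing $M_\varphi$ with the trivial character of $C^*_\lambda(G)$ shows that $\varphi\in B(G)$, with norm at most $\|\varphi\|_M$. Hence $\|\varphi\|_{cb}\le\|\varphi\|_M$. So (i) implies (ii) and (iii).

Next let $\varphi$ satisfy (0.1), and let $\varepsilon$ be bounded. By Lemma 1.2, $\varepsilon\varphi$ and its restrictions to finite sets are uniformly bounded multipliers. Under (ii), $\varepsilon\varphi$ is c.b. Under (iii), it is a pointwise limit of multipliers with uniformly bounded c.b. norms, so it is again c.b. In both cases Theorem 1.1 gives (0.2). Thus each of (ii) and (iii) implies (iv).

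Finally, if $G$ is not amenable, the function of Theorem 0.2 satisfies (0.1). By (b) and Theorem 1.1 it does not satisfy (0.2). So (iv) implies (i). ∎

**Remark 2.5.** If the subgroup $K$ in Lemma 2.4 is finite, then $\mathcal A=\mathcal H$, and the lemma forces $K=G$. Consequently, in a non-amenable group whose amenable subgroups are all finite, $T(\mu^n)/U(\mu^n)\to\infty$ for every admissible $\mu$.

This argument is related to Guivarc'h's theorem [G] that random walks on non-amenable groups are transient at the spectral radius. Lemma 2.4 is also in the spirit of the results of [MYJ] on normalizers of groups of divergence type. Random walks whose returns are governed by an amenable subgroup occur on free products; see [C].

## § 3. Application to positive maps.

**Proof of Corollary 0.3.** Suppose that $G$ is amenable and $M_\varphi$ is positive. Composing with the trivial character shows that $\varphi$ is positive definite. Hence $M_\varphi$ is completely positive.

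Suppose now that $G$ is not amenable. By (2.9) and truncation, there is a finitely supported symmetric $\psi\ge0$ with $U(\psi)=1$ and $T(\psi)>n$. We claim that
$$\varphi=n\delta_e-\psi$$
defines an $n$-positive multiplier that is not completely positive.

The symmetric non-negative matrix $\lambda(\psi)=(\psi(st^{-1}))$ has norm at least $T(\psi)>n$, and this norm is the top of its spectrum. So the matrix $(\varphi(st^{-1}))$ is not positive. Thus $\varphi$ is not positive definite, and $M_\varphi$ is not completely positive.

Let $\tau$ now denote the canonical trace of $C^*_\lambda(G)$, and let $a=(a_{ij})\in M_n(C^*_\lambda(G))$ be positive. We must show that
$$(M_\psi(a_{ij}))\le n\,(\tau(a_{ij})1).$$
After adding a small multiple of the identity and conjugating by an invertible scalar matrix, we may assume that $\tau(a_{ij})=\delta_{ij}$. Write $a_{ij}=\sum_kb_{ki}^*b_{kj}$. The Fourier coefficients of $a_{ij}$ are
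$$\hat a_{ij}(x)=\sum_k\langle\lambda(x^{-1})b_{ki}^*\delta_e,\,b_{kj}^*\delta_e\rangle.$$
Since $U(\psi)=1$, it follows that
$$\|\psi^{1/2}\hat a_{ij}\|_2\le\sum_k\|b_{ki}^*\delta_e\|\,\|b_{kj}^*\delta_e\|\le\tau(a_{ii})^{1/2}\tau(a_{jj})^{1/2}=1.$$
By Lemma 1.2, the function $\psi^{1/2}$ satisfies (0.1) with $C=1$. Applying this to the coefficients $\psi^{1/2}\hat a_{ij}$ gives $\|M_\psi(a_{ij})\|\le1$. The self-adjoint $n\times n$ matrix $(M_\psi(a_{ij}))$ therefore has norm at most $n$, as required. ∎
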